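\documentclass[aps,pre,onecolumn]{revtex4}

\usepackage{amsmath}
\usepackage{amssymb}

\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\sech}{sech}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\hmin}{h_{\min}}
\newcommand{\hmax}{h_{\max}}
\newcommand{\loc}{\mathrm{loc}}

\begin{document}

\title{Phase Counting and a Permanent Two-Phase Region in
  Dispersive Shock Wave Interaction}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
The small-dispersion limit of the Korteweg--de Vries equation is determined
for arbitrary bounded step-like or periodic data. For piecewise constant data
the solution is proved to be, locally, a multiphase wave which obeys Whitham's
equations for all time and has no more phases than the data have downward
steps. Of the six canonical two-step problems, four therefore have at most one
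phase and one has none. In the sixth, two dispersive shock waves merge. Their
two-phase region, previously reported to be transient, is shown never to
close: its width tends to an explicit positive constant.
\end{abstract}

\maketitle

Dispersive shock waves (DSWs) are the expanding wave trains which replace
classical shocks when dispersion outweighs dissipation; they occur in water,
plasmas, superfluids and optical media (cf.\ \cite{EH}). Their basic model is
the Korteweg--de Vries (KdV) equation,
\begin{equation}\label{kdv}
  u_t+uu_x+\epsilon^2u_{xxx}=0,\qquad 0<\epsilon\ll1 .
\end{equation}
According to Whitham theory \cite{Whitham,GP}, a downward step in the data
produces a one-phase DSW and an upward step a rarefaction wave (RW). These
waves interact when there are several steps,
\begin{equation}\label{data}
  u_0(x)=h_j\quad\text{for }x_j<x<x_{j+1},\qquad j=0,\dots,N,
\end{equation}
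where $x_0=-\infty$ and $x_{N+1}=\infty$. For $N=2$, $x_1=0$ and $x_2=L$,
Ablowitz, Baldwin and Hoefer \cite{ABH} distinguished six cases:
\[
\begin{aligned}
 \text{I: }&h_0>h_1>h_2,&\quad \text{II: }&h_0>h_2>h_1,&\quad
 \text{III: }&h_1>h_0>h_2,\\
 \text{IV: }&h_2>h_0>h_1,& \text{V: }&h_1>h_2>h_0,&
 \text{VI: }&h_2>h_1>h_0 .
\end{aligned}
\]
They combined numerics with the multiphase Whitham equations \cite{FFM}, for
which the number of phases is chosen by regularizing the data
(cf.\ \cite{Kodama}). They found a two-phase region in Case~I and reported that
it closes for large time; see also \cite{EH}.

For classes of smooth data, finite-time extinction of the second phase
\cite{GT} and bounds on the number of phases \cite{Grava} are known within
Whitham theory. For fixed $\epsilon$, the DSW is one-phase to leading order as
$t\to\infty$ \cite{AB,EGKT}. The classical theory of the limit $\epsilon\to0$
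\cite{LL,Ven,DVZ} works with WKB approximations to the spectral data of special
profiles; exact analytic profiles are treated in \cite{CG}. The most general
result we know is due to Quastel and Rodriguez \cite{QR}, who obtain the weak
limits of $u$ and $u^2$ for all data in $L^2(\R)$. Their KdV theorem concerns
decaying data, and it does not give the form of the oscillations or the number
of phases.

In this letter we prove that the limit exists for bounded step-like and
periodic data, and for (\ref{data}) we identify the oscillations. We state the
result for Case~I first, then that for $N$ steps, and then the spectral
characterization of the limit on which both rest. Next we analyze this
characterization, count the phases, and compute the two-phase region. The
convergence proofs come last.

\medskip

In Case~I, a Galilean shift and a scaling of $u$, $t$ and $\epsilon$, which
leave lengths unchanged, give $(h_0,h_1,h_2)=(1,m,0)$ with $0<m<1$. In terms of
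the complete elliptic integrals $K=K(m)$ and $E=E(m)$, let
\begin{equation}\label{av}
 a(m)=\frac{E-(1-m)K}{K\sqrt{m(1-m)}},\qquad
 v(m)=\frac{1+m}{3}-\frac23\,\frac{m(1-m)K}{E-(1-m)K}.
\end{equation}
Here $v$ is the middle Whitham speed, and $v'>0$ by genuine nonlinearity
\cite{Lev}.

\smallskip\noindent\textbf{Result 1.} {\itshape
In the limit $\epsilon\to0$, the two-phase region of Case~I is a nonempty open
interval for every $t>3L/(2+4m)$. As $t\to\infty$, its ends $X_1<X_2$ satisfy
\begin{equation}\label{width}
 X_i=v(m)\,t+\frac{L\ln t}{\pi a(m)}+O(1),\qquad
 X_2-X_1\to\frac{(4-\ln3)\,L}{\pi\,a(m)} .
\end{equation}}

For the values $m=0.4$ and $L=8$ used in \cite{ABH}, the limiting width is
about $19$. The region occupies a fraction $O(1/t)$ of the DSW, and its
additional spectral band has length $O(1/t)$. It therefore appears to close on
a scale proportional to $t$. There is no conflict with \cite{GT}, where the
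data are smooth, or with \cite{AB,EGKT}, where $\epsilon$ is fixed.

\medskip

To say precisely what a phase is, put $\delta=\sqrt6\,\epsilon$ and write the
Lax pair of (\ref{kdv}) as
\begin{equation}\label{lax}
 \delta^2\psi_{xx}+u\psi=\lambda\psi,\qquad
 \psi_t=\tfrac16u_x\psi-\tfrac13(u+2\lambda)\psi_x .
\end{equation}
A $g$-phase wave is a finite-gap potential $V(y)$, for which $\partial_y^2+V$
has spectrum
$S=(-\infty,r_1]\cup[r_2,r_3]\cup\dots\cup[r_{2g},r_{2g+1}]$. It is a constant
if $g=0$ and a cnoidal wave if $g=1$. Let $p_S$ and $q_S$ be the usual Abelian
integrals: their real parts vanish on $S$ and are harmonic off $S$, and
\[
 p_S=\lambda^{1/2}-\tfrac12\bar u_S\lambda^{-1/2}+\cdots,\qquad
 q_S=\tfrac23\lambda^{3/2}+O(\lambda^{-1/2}),
\]
where $\bar u_S$ is the mean of $V$. All roots are principal.

\smallskip\noindent\textbf{Result 2.} {\itshape
For the data (\ref{data}) there are continuous functions
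$\ell_1\ge\dots\ge\ell_N$ of $x$ and $t>0$, nondecreasing in $x$, such that,
with $\ell_0=\infty$ and $\ell_{N+1}=-\infty$, the set
\begin{equation}\label{S}
 S(x,t)=\text{closure of }\bigcup_{j=0}^N(\ell_{j+1},\ell_j)\cap(-\infty,h_j)
\end{equation}
has the following properties.

(a) Its number of gaps, $g(x,t)$, is at most the number of downward steps of
$u_0$.

(b) The Whitham equations $\partial_tp_S+\partial_xq_S=0$ of \cite{FFM} hold in
distributions on all of $t>0$, and $u^\epsilon(\cdot,t)$ converges weakly to
$\bar u_S$ for each $t>0$.

(c) For each $t>0$, every Young measure $\mu_x$ of the local profiles
$V^\epsilon_x(y)=u^\epsilon(x+\delta y,t)$ is, for almost every $x$,
translation invariant and concentrated on the $g$-phase waves with spectrum
$S(x,t)$.}
\smallskip

A Young measure is a family of probability measures such that, along a sequence
$\epsilon\to0$, $F(V_x^\epsilon)\to\int F\,d\mu_x$ weakly in $x$ for every
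bounded continuous $F$ on $H^{-1}_\loc(\R)$. Every sequence has a subsequence
which generates one. By (a), Cases II--V never have more than one phase and
Case~VI has none. In these five cases $\mu_x$ is unique, since a cnoidal wave
has only one invariant distribution of phase.

\medskip

Both results follow from a description of the limit for general data. Call a
family $u^\epsilon$ of solutions \emph{admissible} if each member is smooth,
with bounded derivatives of all orders on every strip $0\le t\le T$, and
\begin{equation}\label{adm}
 \hmin\le u^\epsilon(\cdot,0)\le\hmax,\qquad
 u^\epsilon(\cdot,0)\to u_0\ \text{in }L^1_\loc,\qquad
 \sup_{\epsilon,\;x,\;t\le T}\int_x^{x+1}(u^\epsilon)^2<\infty .
\end{equation}
For real $y$ and complex $\lambda$, define
\[
 G_y(\lambda)=\re\int_0^y\sqrt{\lambda-u_0(s)}\,ds .
\]

\smallskip\noindent\textbf{Result 3.} {\itshape
For an admissible family and each $(x,t)$, there is exactly one function
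$G(\lambda)=G(x,t;\lambda)$ on $\C\setminus\R$ such that

(i) $G$ is harmonic and $G(\bar\lambda)=G(\lambda)$;

(ii) $|G-G_y|$ extends to a subharmonic function on $\C$ for every real $y$;

(iii) $G-\re(x\lambda^{1/2}-\frac23t\lambda^{3/2})\to0$ as $\lambda\to\infty$.

\noindent
The next term in (iii) has the form $-\frac12U(x,t)\re\lambda^{-1/2}$, and
$u^\epsilon(\cdot,t)\to U_x(\cdot,t)$ in distributions for every $t\ge0$.
Moreover, $|G(x,t;\cdot)-G(x',t';\cdot)|$ is subharmonic on $\C$ for any two
points.}
\smallskip

Condition (ii) resembles Kruzhkov's entropy condition \cite{Kruzhkov}, moved to
the spectral plane. It comes from the subharmonicity of logarithms of transfer
matrices, which is familiar for Lyapunov exponents \cite{CS}.

Result~3 applies to the exact solutions with any bounded data
$u_0\in u_s+L^2(\R)$, where $u_s$ is a constant plus a multiple of $\tanh x$.
Indeed, (\ref{kdv}) is globally well posed in $u_s+H^k$ for $k=-1$ and for
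integers $k\ge3$ \cite{Laurens}. For each $\epsilon$, mollify $u_0$ so finely
that the solution changes by less than $\epsilon^2$ in $H^{-1}$ for
$t\le1/\epsilon$. This alters neither the weak limit nor the Young measures.
The smooth solutions are admissible by Gronwall's inequality, since $f=u-u_s$
obeys
\[
 \frac{d}{dt}\int f^2=-\int u_s'f^2-2\int f\,(u_su_s'+\epsilon^2u_s''').
\]
Bounded periodic data are covered in the same way, by well-posedness in $L^2$
\cite{Bourgain} and conservation of the $L^2$ norm.

The limit $t\to\infty$ at fixed $\epsilon$ is also included, because $u(Tx,Tt)$
solves (\ref{kdv}) with dispersion $\epsilon/T$ and with data that tend to a
single step as $T\to\infty$. Hence, for any bounded $u_0\in u_s+L^2$,
$u(t\xi,t)$ tends weakly in $\xi$ to the mean profile of that single step.

\medskip

We begin the proofs with the consequences of (i) and (ii). Let $W=G-G_y$ and
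$W_\pm=\max(\pm W,0)$. A nonnegative subharmonic function lies in $H^1_\loc$.
Since $|\nabla W|=|\nabla|W||$ almost everywhere off the axis and $W$ is even,
$W\in H^1_\loc(\C)$ too. Test $\Delta|W|\ge0$ with $\phi\min(W_\pm/\eta,1)$,
where $0\le\phi\in C_c^\infty$. Dropping a nonnegative term and letting
$\eta\to0$ gives $\int\nabla W_\pm\cdot\nabla\phi\le0$. So \emph{$W_+$ and
$W_-$ are both subharmonic.}

Let $G^*$ and $G_*$ be the upper and lower limits of $G$ at a real point. A
subharmonic function equals its essential upper limit everywhere. At this
point, therefore, $W_+=(G^*-G_y)_+$, $W_-=(G_y-G_*)_+$ and $|W|=\max(W_+,W_-)$.
As $y\to\pm\infty$, $W_\pm$ decreases to zero off the axis; the limit is
subharmonic, so it vanishes everywhere. Hence
\begin{equation}\label{range}
 \inf_yG_y\le G_*\le G^*\le\sup_yG_y .
\end{equation}
If $G_*<G^*$, some $G_y$ lies strictly between them, and $W_+$ and $W_-$ are
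both positive at the point. This contradicts $|W|=W_++W_-$, which holds almost
everywhere and hence everywhere. Thus $G$ is continuous on $\C$.

By (\ref{range}), $G=0$ on $(-\infty,\hmin]$. Near a real $\lambda>\hmax$ we can
arrange $G_y<G<G_{y'}$, where both bounds are harmonic. Then (ii) makes $G$
both subharmonic and superharmonic. So $G$ is harmonic in
$\Omega=\C\setminus(-\infty,\hmax]$.

Now let $G$ and $\tilde G$ both satisfy (i) and (ii). Near a real point where
$G>\tilde G$, (\ref{range}) provides a $G_y$ strictly between them, and
$G-\tilde G=|G-G_y|+|\tilde G-G_y|$. So $G-\tilde G$ is subharmonic wherever it
is positive. If its upper limit at infinity is at most zero, the maximum
principle gives $G\le\tilde G$. This proves the uniqueness in Result~3 and shows
that $G$ is nondecreasing in $x$.

The rest of Result~3 is proved near the end of the letter, using only the facts
just established. We assume it until then. Let $D$ be the increment of $G$ under
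a displacement $(\Delta x,\Delta t)$, let $\tau=|\Delta x|+|\Delta t|$, and put
\[
 D_0=\re\big\{[\Delta x-\tfrac13(\hmin+2\lambda)\Delta t]
     \sqrt{\lambda-\hmin}\,\big\}.
\]
The function $D-D_0$ is harmonic in $\Omega$ and vanishes on $(-\infty,\hmin]$
and at infinity. Hence $|D-D_0|\le e\,\omega$, where $e$ is the maximum of
$|D-D_0|$ on $[\hmin,\hmax]$ and $\omega(\lambda)$ is the harmonic measure of
this interval in $\Omega$. On a large circle $\omega\le1/2$, and the maximum
principle for $|D|$ gives $e\le e/2+C\tau$. Therefore
\begin{equation}\label{lip}
 |D-D_0|\le C\tau\,\omega(\lambda),
\end{equation}
where $C$ depends only on $\hmin$ and $\hmax$.

Since $G(0,0;\cdot)=0$, (\ref{lip}) bounds $G$ and makes (iii) uniform. If the
points $(x,t)$ converge and the data converge boundedly in $L^1_\loc$, every
limit of the corresponding functions $G$ satisfies (i)--(iii). By uniqueness,
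they converge off the axis to the solution of the limiting problem.

\medskip

The phases can be counted because, for $t>0$, the function $W=G-G_y$ changes
sign only once along the axis. Call a real point \emph{positive} if $W>0$ at all
nearby nonreal points, and \emph{negative} if $W<0$ at all of them. Such points
are dense: if $W$ vanishes on an interval, its normal derivative there is
analytic and not identically zero.

For large $k=\sqrt\lambda$, reflection in $\re k=0$ shows that $W$ is the real
part of an odd Laurent series with real coefficients and leading term
$-\frac23tk^3$. Thus
\[
 W/\re k=\tfrac23t\,[3(\im k)^2-(\re k)^2]+O(1),
\]
with the same error in the angular derivative. On a large upper semicircle
$|\lambda|=R$, therefore, $W$ changes sign once, and is positive on the left and
negative on the right.

Let $b$ be a positive point. The adjacent component of $\{W>0\}$ is unbounded,
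by the maximum principle for $W_+$. By symmetry it contains an arc in the upper
half-plane from $b$ to the semicircle; continue this arc along the semicircle to
$-R$. The arc and its mirror image form a closed curve around $(-R,b)$ on which
$W_-=0$. Hence $W_-=0$ inside, and by the strong maximum principle every point
left of $b$ is positive. Likewise, every point right of a negative point is
negative. So there is a finite number $\ell(y)$ such that
\begin{equation}\label{sign}
 \text{real points }\lambda<\ell(y)\text{ are positive, and real points }
 \lambda>\ell(y)\text{ are negative.}
\end{equation}

By monotonicity of $W$, $\ell$ is nonincreasing in $y$ and nondecreasing in $x$.
It is also jointly continuous in $x$, $t$, $y$ and the data. To see this, suppose
that $W_n\to W$ while the corresponding numbers stay below some $\ell'<\ell$. By
(ii) and (\ref{sign}), $W_n$ is superharmonic for $\re\lambda>\ell'$. There
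$(W_n)_+\le C|\im\lambda|$ locally, since $(W_n)_+$ is bounded, subharmonic and
zero on the axis. So $W$ is superharmonic near $(\ell',\ell)$, zero on this
interval and positive beside it, which violates the minimum principle. The
opposite case is symmetric.

For the data (\ref{data}), put $\ell_j=\ell(x_j)$. We claim that, for
$\ell_{j+1}<\lambda<\ell_j$ and any finite $y\in[x_j,x_{j+1}]$,
\begin{equation}\label{bands}
 G(\lambda)=G_y(\lambda)\ \text{ if }\lambda<h_j,\qquad
 G-G_y\ \text{ is harmonic near $\lambda$ if }\lambda>h_j .
\end{equation}
For $0<j<N$, the functions $G-G_{x_j}$ and $G_{x_{j+1}}-G$ are nonnegative and
subharmonic near $\lambda$. Their sum is $(x_{j+1}-x_j)\re\sqrt{\lambda-h_j}$,
which vanishes for $\lambda<h_j$ and is harmonic for $\lambda>h_j$. The same is
then true of each term. For $j=0$ or $N$, use (\ref{range}) and (\ref{sign}) when
$\lambda<h_j$, and replace the infinite endpoint by a sufficiently distant one
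when $\lambda>h_j$.

Define $S$ by (\ref{S}) and let $r$ be the left end of a bounded component. The
interval $(\ell_{j+1},\ell_j)$ just to the right of $r$ has $h_j>r$. The interval
$(\ell_{i+1},\ell_i)$ just to its left has $i>j$ and $h_i<r$. Hence some step
$x_n$ with $j<n\le i$ is downward, and $\ell_n=r$. Different components give
different steps, which proves Result~2(a).

By (\ref{lip}), the difference quotients of $G$ in $x$ or $t$ are locally
bounded. By (\ref{bands}) and the continuity of the $\ell_j$, any limit of them
vanishes on $S$ and is harmonic off $S$, except possibly at finitely many points.
Its behavior at infinity is fixed by (\ref{lip}). The maximum principle
identifies the limit, so off the axis
\begin{equation}\label{grad}
 \partial_xG=\re p_S,\qquad \partial_tG=-\re q_S .
\end{equation}
Equality of mixed derivatives gives the Whitham equations, and the coefficient
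of $\lambda^{-1/2}$ gives $U_x=\bar u_S$. This proves Result~2(b).

The maximum principle also gives $\partial_xG\ge\re\sqrt{\lambda-\hmax}$. As
$x\to\infty$, therefore, $W\to\infty$ at each $\lambda>\hmax$. As $x\to-\infty$,
the upward normal derivative of $W$ tends to $-\infty$ at each $\lambda<\hmin$.
Hence each $\ell_j(\cdot,t)$ maps $\R$ onto $\R$.

\medskip

We now return to Case~I, where $G_0=0$ and $G_L=L\re\sqrt{\lambda-m}$. By
(\ref{S}), there are two phases exactly when $0<\ell_2<m<\ell_1<1$. Let
\[
\begin{aligned}
 X_1&=\max\{x:\ell_1\le m\},&\qquad X_2&=\min\{x:\ell_2\ge m\},\\
 Y_1&=\max\{x:\ell_2\le 0\},& Y_2&=\min\{x:\ell_1\ge 1\}.
\end{aligned}
\]
The two-phase region is $\max(X_1,Y_1)<x<\min(X_2,Y_2)$. Continuity gives
$X_1<Y_2$ and $Y_1<X_2$, so the region is nonempty if $Y_1<Y_2$ and $X_1<X_2$.

Suppose $Y_2\le Y_1$. Then $\ell_2\le0$ and $\ell_1\ge1$ at some $x$, where
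(\ref{bands}) and (iii) force
$G=\re\{[x-\frac13(m+2\lambda)t]\sqrt{\lambda-m}\,\}$. By (\ref{sign}),
$G(1)\ge0$, so $x\ge(m+2)t/3$. The normal derivative of $G-G_L$ on $(0,m)$ is
$[x-L+(m-2\lambda)t]/(2\sqrt{m-\lambda})$. It must be nonpositive, so
$x\le L-mt$. Together these give $t\le3L/(2+4m)$. At all later times,
$Y_1<Y_2$.

Next consider a point where either $\ell_1=m$ and $r:=\ell_2\in(0,m]$, or
$\ell_2=m$ and $r:=\ell_1\in[m,1)$. In both situations (\ref{bands}) says that
$G=0$ on $S_r=(-\infty,0]\cup[r,1]$ and that $G-G_L$ is harmonic off $S_r$. The
Laplacian of $G_L$ is the measure $L\,ds/\sqrt{m-s}$ on $s<m$. So
\begin{equation}\label{green}
 G=\re(xp_r-tq_r)
   -\frac{L}{2\pi}\int_0^{\min(r,m)}\frac{\Gamma_r(\lambda,s)\,ds}{\sqrt{m-s}},
\end{equation}
where $p_r$ and $q_r$ belong to $S_r$, and $\Gamma_r\sim-\ln|\lambda-s|$ is the
Green's function of $\C\setminus S_r$.

We expand near the band edge in $z=\sqrt{r-\lambda}$. With $\nu=1-E(r)/K(r)$,
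\[
 p_r'=\frac{\lambda-\nu}{2\sqrt{\lambda(\lambda-r)(\lambda-1)}},\qquad
 q_r'=\frac{\lambda^2-\frac12(1+r)\lambda+\frac13r-\frac16(1+r)\nu}
           {\sqrt{\lambda(\lambda-r)(\lambda-1)}} ,
\]
where the root is taken factor by factor. In the notation (\ref{av}), this gives
\[
 \re(\xi p_r-q_r)=\re(c_1z+c_3z^3+\cdots),\qquad c_1=a(r)[\xi-v(r)].
\]
The derivative of this function in $r$, at fixed $\lambda$ and $\xi$, is
$\re[c_1/(2z)+(\partial_rc_1+\frac32c_3)z+\cdots]$. When $\xi=v(r)$, the
derivative is bounded, harmonic off $S_r$, and zero on $S_r$ and at infinity, so
it vanishes. Hence $c_3=\frac23a(r)v'(r)$ when $\xi=v(r)$. We write
$\beta=\frac23a(m)v'(m)>0$.

With $\sigma=\sqrt{r-s}$, the Green's function of $\C\setminus[r,\infty)$ is
$\ln|(z+\sigma)/(z-\sigma)|$. Its difference from $\Gamma_r$ is harmonic in a
fixed half-disc about $z=0$ and vanishes on $\re z=0$. For $r$ near $m$, this
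difference is continuous in $r$ and, by the maximum principle, bounded uniformly
in $s$. So (\ref{green}) becomes
\begin{equation}\label{local}
 G=\re B(z)-\frac L\pi\int_{\sqrt{(r-m)_+}}^{\sqrt r}
   \ln\left|\frac{z+\sigma}{z-\sigma}\right|
   \frac{\sigma\,d\sigma}{\sqrt{\sigma^2+m-r}},
\end{equation}
where $B$ is odd and analytic in a fixed disc, with real coefficients, and
\begin{equation}\label{alpha}
 \alpha:=B'(0)=a(r)[x-v(r)t]+Lc(r)
\end{equation}
for a continuous function $c$.

If $r=m$, the integral in (\ref{local}) behaves like $2z\ln(1/z)$ as
$z\downarrow0$. Then $G<0$ just left of $\ell_1=m$, contrary to (\ref{sign}). So
$\ell_1=\ell_2=m$ never occurs, which means that $X_1<X_2$. This proves the first
assertion of Result~1.

Now let $t\to\infty$. The function $G(t\xi,t;\cdot)/t$ solves (i)--(iii) at the
point $(\xi,1)$ for the data $u_0(t\,\cdot)$. By continuity, $\ell_1(t\xi,t)$ and
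$\ell_2(t\xi,t)$ both tend to the number $\ell_*(\xi)$ belonging to the single
step from $1$ to $0$. Where $\ell_*=r\in(0,1)$, that step has
$G=\re(\xi p_r-q_r)$, and the sign change at $r$ forces $c_1=0$, that is,
$\xi=v(r)$. So $\ell_*=v^{-1}$ near $v(m)$. It follows that $X_i/t\to v(m)$, that
$r\to m$ at both $X_i$, and that the two-phase region is $(X_1,X_2)$ for large
$t$. At both ends, as $t\to\infty$ and $z\to0$,
\begin{equation}\label{B}
 B(z)=\alpha z+\beta tz^3[1+o(1)],\qquad
 B'(z)=\alpha+3\beta tz^2[1+o(1)].
\end{equation}

At $X_1$, put $\rho=m-r>0$. The normal derivative of $G$ at $\lambda=r+\zeta^2$
is $F(\zeta)/(2\zeta)$, where
\[
 F(\zeta)=B'(i\zeta)-\frac{2L}\pi\int_0^{\sqrt r}
   \frac{\sigma^2\,d\sigma}{(\sigma^2+\zeta^2)\sqrt{\sigma^2+\rho}} .
\]
By (\ref{sign}), this derivative lies between $0$ and $L/(2\sqrt{m-\lambda})$ on
$(r,m)$ and is nonpositive on $(m,1)$. Hence $F(0)=F(\sqrt\rho)=0$. The first
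equation gives
\begin{equation}\label{alphaval}
 \alpha=\frac{2L}\pi\ln\frac{\sqrt r+\sqrt m}{\sqrt\rho}.
\end{equation}
Their difference gives
\[
 3\beta t\rho\,[1+o(1)]
 =\frac{2L}\pi\int_0^{\sqrt r}\frac{\rho\,d\sigma}{(\sigma^2+\rho)^{3/2}}
 \to\frac{2L}{\pi}.
\]

At $X_2$, put $\rho=r-m>0$. Now $G$ is the real part of an odd analytic function
near $z=0$. It changes sign at $r=\ell_1$, so its linear coefficient vanishes;
this is (\ref{alphaval}) again. Also $G(m)=G_L(m)=0$, because $\ell_2=m$. Setting
$z=\sqrt\rho$ in (\ref{local}), subtracting the linear terms and rescaling
$\sigma$, we get
\[
 \beta t\rho\,[1+o(1)]=\frac L\pi\int_1^{\sqrt{r/\rho}}
   \left(\ln\frac{\sigma+1}{\sigma-1}-\frac2\sigma\right)
   \frac{\sigma\,d\sigma}{\sqrt{\sigma^2-1}}
 \to\frac L\pi\int_1^\infty\frac{2\,d\sigma}{\sigma^2\sqrt{\sigma^2-1}}
 =\frac{2L}\pi,
\]
after an integration by parts.

Thus the two values of $\rho$ obey $t\rho_1\to2L/(3\pi\beta)$ and
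$t\rho_2\to2L/(\pi\beta)$. Solving (\ref{alpha}) for $x$ and using
(\ref{alphaval}) gives the first formula in (\ref{width}), and
\[
 X_2-X_1=v'(m)\,t(\rho_1+\rho_2)+\frac{L}{\pi a(m)}\ln\frac{\rho_1}{\rho_2}+o(1)
 \to\frac{4L}{\pi a(m)}-\frac{L\ln3}{\pi a(m)} .
\]
This proves Result~1. Inside the region, $\ell_1-\ell_2\le\rho_1+\rho_2=O(1/t)$.

\medskip

We next prove the existence and convergence statements in Result~3. For
$\lambda\in\Omega$, let $\psi_\pm$ be the solutions of (\ref{lax}) which decay as
$x\to\pm\infty$; this decay and the spectrum are preserved in time. Put
$n_\pm=\mp\delta\,\partial_x\psi_\pm/\psi_\pm$ and $p=(n_++n_-)/2$. Let
$\Phi^\epsilon=\frac\delta2\ln(\psi_-/\psi_+)$, normalized to vanish at $(0,0)$.
Then $p\psi_+\psi_-$ is constant, and
\begin{equation}\label{ric}
 \mp\delta\,\partial_xn_\pm+n_\pm^2=\lambda-u,\qquad
 \Phi^\epsilon_x=p,\qquad \Phi^\epsilon_t=-\tfrac13(u+2\lambda)p .
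\end{equation}
The last two equations are the conservation law for the reciprocal of the
diagonal Green's function (cf.\ \cite{KV}). Differentiating the first in
$\lambda$ yields an identity of Johnson--Moser type \cite{JM},
\begin{equation}\label{jm}
 \frac1p-2\partial_\lambda p=\frac\delta2\,\partial_x
 \left[\frac{\partial_\lambda n_--\partial_\lambda n_+}{p}\right].
\end{equation}

By Weyl theory, $n_\pm$ are Herglotz functions, analytic in $\Omega$. On
$(\hmax,\infty)$ they are real, increasing and concave, and $p>0$. So the bracket
in (\ref{jm}) is bounded by $2/|\im\lambda|$ off the axis and by
$2/(\lambda-\hmax)$ on it. Let $\lambda_j=\hmax+j$ and
$A=\sum_\pm(|n_\pm(\lambda_1)|+|n_\pm(\lambda_2)|)$. The functions $1/p$ and
$[n_\pm(\lambda)-n_\pm(\lambda_1)]/(\lambda-\lambda_1)$ each have the form
$f=f_\infty+\int d\varrho(s)/(\lambda-s)$, with $f_\infty\ge0$ and $\varrho$ a
positive measure on $(-\infty,\hmax]$. Hence
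\begin{equation}\label{herg}
 |f(\lambda)|\le Cf(\lambda_2)\frac{1+|\lambda|}{d(\lambda)},\qquad
 \|f\|_{L^{3/2}(|\lambda|<R)}\le C_Rf(\lambda_2),
\end{equation}
where $d(\lambda)$ is the distance to $(-\infty,\hmax]$ and the norm is taken
with respect to area.

Let $\phi$ be a translate of $\sech x$, so that $|\phi'|\le\phi$, and let
$n=n_\pm$. For real $\lambda$, square the equation
$n^2-\lambda\mp\delta n_x=-u$. The cross term is a derivative, so
$\int\phi(n^2-\lambda)^2\le\int\phi u^2+2\delta\int\phi|n^3/3-\lambda n|$. For
$\delta$ small, depending on $\lambda$, it follows that
\begin{equation}\label{L4}
 \int\phi\,(n^2-\lambda)^2\le1+2\int\phi u^2\le C .
\end{equation}
Thus $A$ is bounded in $L^4_\loc$ and, by (\ref{jm}), $1/p(\lambda_2)$ is bounded
in $L^1_\loc$, uniformly for $t\le T$.

By (\ref{ric}) and (\ref{herg}), $\Phi_x^\epsilon$ and $\Phi^\epsilon_t$ are
bounded in $L^\infty_tL^4_\loc$ and $L^\infty_tL^{4/3}_\loc$. Averaging over short
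intervals in $x$ shows that the $\Phi^\epsilon$ are equicontinuous in $(x,t)$. A
subsequence therefore converges, locally uniformly in $(x,t)$ and
$\lambda\in\Omega$, to a function $\Phi$ with
\begin{equation}\label{growth}
 |\Phi|\le C(1+|\lambda|)^3/d(\lambda).
\end{equation}
By the second bound in (\ref{herg}), the convergence also holds in
$L^1_\loc(\C)$. We show that $G=\re\Phi$, which clearly satisfies (i), also
satisfies (ii) and (iii).

At $t=0$ and for real $\lambda>\hmax$, we have $n\ge0$ because $u\le\hmax$. Let
$f\ge c_0=\sqrt{\lambda-\hmax}$ be smooth, with $f$ and $f'$ bounded. Multiplying
the Riccati equation by $\phi\operatorname{sgn}(n-f)$ gives
\[
 (c_0-\delta)\int\phi\,|n-f|\le\int\phi\,|\lambda-u-f^2|+O(\delta).
\]
Letting $f$ approximate $\sqrt{\lambda-u_0}$, we find
$n\to\sqrt{\lambda-u_0}$ in $L^1_\loc$. By analyticity, $G(y,0;\cdot)=G_y$.

Let $\mathcal T(\lambda)$ be the matrix which carries $(\psi,\delta\psi_x)$ from a
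point $P'=(x',t')$ to a point $P=(x,t)$ under (\ref{lax}). It is entire in
$\lambda$, so $\delta\ln\|\mathcal T\|$ is subharmonic on $\C$. In $\Omega$, with
$\theta=\Phi^\epsilon(P)-\Phi^\epsilon(P')$,
\[
 \mathcal T=M(P)\begin{pmatrix}e^{\theta/\delta}&0\\0&e^{-\theta/\delta}
 \end{pmatrix}M(P')^{-1},\qquad
 M=\frac1{\sqrt p}\begin{pmatrix}1&1\\n_-&-n_+\end{pmatrix}.
\]
Since $\det M=-2$,
\[
 \big|\,\delta\ln\|\mathcal T\|-|\re\theta|\,\big|
 \le\delta\ln\big(\|M(P)\|\,\|M(P')\|\big).
\]
Move $P$ and $P'$ by at most $\delta$ in $x$, to points where
$A+1/p(\lambda_2)\le C/\delta$. By equicontinuity this does not change the limit
of $\theta$. By (\ref{herg}), the right side now tends to zero in
$L^1_\loc(\C)$. So $|G(P)-G(P')|$ is an $L^1_\loc$ limit of subharmonic functions.
This proves the last assertion of Result~3, and $P'=(y,0)$ gives (ii).

As shown earlier, (i) and (ii) imply that $G$ vanishes continuously on
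$(-\infty,\hmin]$. By reflection, $\Phi=\sum\gamma_jk^j$ for large
$k=\sqrt\lambda$, with $j$ odd and $\gamma_j$ real. On $|k|=R$ we have
$|1-k^4/R^4|=2|\im\lambda|/R^2$, so (\ref{growth}) gives
$(1-k^4/R^4)\Phi=O(R^4)$. Cauchy's formula gives
$\gamma_j-R^{-4}\gamma_{j-4}=O(R^{4-j})$, and hence $\gamma_j=0$ for $j>4$. At
fixed $R$, the same formula shows that the $\gamma_j$ are continuous in $(x,t)$
and that the expansion is locally uniform.

To find the coefficients, take $k$ large and real, and put $w=n-k$. Then
\[
 k|w|\le\tfrac32|n^2-k^2|+2A^2 .
\]
This is clear if $n\ge0$. If $n<0$, then $|n|\le|n(\lambda_1)|$ and
$k|w|\le\frac32k^2+\frac12n^2$, which gives the same bound. By (\ref{L4}),
$\limsup_{\epsilon\to0}\int\phi w^2\le C/k^2$. The Riccati equation reads
$u+2kw=-w^2\pm\delta w_x$, so
\[
 n=k-\frac{u}{2k}-\frac{w^2\mp\delta w_x}{2k},\qquad
 (u+2k^2)n=2k^3+uw-k(w^2\mp\delta w_x).
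\]
Letting $\epsilon\to0$ in (\ref{ric}), we obtain, in distributions,
\[
 \Phi_t=-\tfrac23k^3+O(k^{-1}),\qquad \Phi_x=k-\frac{\bar u}{2k}+O(k^{-3}).
\]
The second formula holds at each $t$, for any weak limit $\bar u$ of
$u^\epsilon(\cdot,t)$. Since $\Phi(0,0)=0$, we get $\gamma_3=-\frac23t$ and
$\gamma_1=x$, which is (iii), and $\bar u=U_x$ with $U=-2\gamma_{-1}$. By
uniqueness the whole family converges. This proves Result~3.

\medskip

Finally, we prove Result~2(c) by adapting an argument of Kotani \cite{Kotani}.
By (\ref{adm}) and Chebyshev's inequality, for $x$ in a bounded interval and
outside a set of arbitrarily small measure, the profiles $V_x^\epsilon$ lie in a
fixed bounded subset of $L^2_\loc$. Its closure is compact in $H^{-1}_\loc$, so
Young measures exist. They are translation invariant because a shift of $y$ is an
$O(\delta)$ shift of $x$. The bound $\partial_y^2+V\le\hmax$ passes to the limit,
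so every limiting $V$ is limit-point at $\pm\infty$. The Weyl functions $n_\pm$
at $y=0$ are therefore continuous functions of $V$ on these compact sets.

Fix $\eta=\im\lambda>0$ and put $b_\pm=\im n_\pm>0$. By (\ref{grad}) and
(\ref{jm}), $p\to p_S$ and $1/p\to2p_S'$ in distributions. The imaginary part of
the Riccati equation is $\eta/b_\pm=2\re n_\pm\mp\delta\,\partial_x\ln b_\pm$.
Integrating against $\phi$ and using $|\ln b|\le b+1/b$ shows that $1/b_\pm$ is
bounded in $L^1_\loc$. Hence $1/b_++1/b_-\to4\re p_S/\eta$. Now
\[
 \frac1{b_+}+\frac1{b_-}+2\im\frac1p
 =\left(\frac1{b_+}+\frac1{b_-}\right)\frac{|n_-+\bar n_+|^2}{4|p|^2}
 \ge\frac{|n_-+\bar n_+|^2}{2|p|^3}.
\]
By Fatou's lemma, for almost every $x$ and all $\lambda$ in the upper half-plane,
\[
 \int\frac{|n_-+\bar n_+|^2}{2|p|^3}\,d\mu_x
   \le4\left(\frac{\re p_S}\eta+\im p_S'\right),\qquad
 \int\left|\im\frac1p\right|d\mu_x\le-2\im p_S' .
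\]

As $\eta\to0$, the first bound tends to zero locally uniformly in the interior of
$S$, where $\re p_S$ vanishes. Thus $\mu_x$-almost every $V$ has $n_-=-\bar n_+$
almost everywhere on $S$; that is, $V$ is reflectionless on $S$. The second bound
tends to zero locally uniformly off $S$, so the spectral measure of $V$ at $y=0$
is carried by $S$. By translation invariance the same holds at every rational
$y$, so the spectrum of $V$ lies in $S$. For a finite union of intervals, these
two properties force $n_\pm$ to be the Weyl functions of a finite-gap potential
with spectrum $S$ \cite{refl}. The Weyl functions determine $V$, by the
Borg--Marchenko theorem, and the proof is complete.

\medskip

In summary, the small-dispersion limit for bounded step-like or periodic data is
the unique solution of (i)--(iii). For piecewise constant data, Whitham's
multiphase description is valid for all time, with at most one phase for each
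downward step. Only Case~I of the six has two phases, and there the second phase
survives in a strip of limiting width $(4-\ln3)L/[\pi a(m)]$. The method gives no
rate of convergence in $\epsilon$, and it does not locate individual crests or
solitons.

\begin{thebibliography}{99}

\bibitem{EH} G. A. El and M. A. Hoefer, Physica D \textbf{333}, 11 (2016).

\bibitem{Whitham} G. B. Whitham, Proc. R. Soc. A \textbf{283}, 238 (1965).

\bibitem{GP} A. V. Gurevich and L. P. Pitaevskii, Sov. Phys. JETP \textbf{38},
291 (1974).

\bibitem{ABH} M. J. Ablowitz, D. E. Baldwin, and M. A. Hoefer, Phys. Rev. E
\textbf{80}, 016603 (2009); arXiv:0904.3160.

\bibitem{FFM} H. Flaschka, M. G. Forest, and D. W. McLaughlin, Commun. Pure
Appl. Math. \textbf{33}, 739 (1980).

\bibitem{Kodama} Y. Kodama, SIAM J. Appl. Math. \textbf{59}, 2162 (1999);
G. Biondini and Y. Kodama, J. Nonlinear Sci. \textbf{16}, 435 (2006).

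\bibitem{GT} T. Grava and F.-R. Tian, Commun. Pure Appl. Math. \textbf{55},
1569 (2002).

\bibitem{Grava} T. Grava, Math. Phys. Anal. Geom. \textbf{4}, 65 (2001);
arXiv:nlin/0007016.

\bibitem{AB} M. J. Ablowitz and D. E. Baldwin, Phys. Rev. E \textbf{87}, 022906
(2013); see also arXiv:1301.1032.

\bibitem{EGKT} I. Egorova, Z. Gladka, V. Kotlyarov, and G. Teschl, Nonlinearity
\textbf{26}, 1839 (2013).

\bibitem{LL} P. D. Lax and C. D. Levermore, Commun. Pure Appl. Math.
\textbf{36}, 253, 571, 809 (1983).

\bibitem{Ven} S. Venakides, Commun. Pure Appl. Math. \textbf{38}, 125 (1985);
Trans. Amer. Math. Soc. \textbf{301}, 189 (1987).

\bibitem{DVZ} P. Deift, S. Venakides, and X. Zhou, Int. Math. Res. Not.
\textbf{1997}, no.~6, 285.

\bibitem{CG} T. Claeys and T. Grava, SIAM J. Math. Anal. \textbf{42}, 2132
(2010); arXiv:0911.5686.

\bibitem{QR} J. Quastel and C. A. Rodriguez, \emph{Hydrodynamic large deviations
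for the Airy lines and the zero dispersion limit of the Kadomtsev--Petviashvili
equation}, arXiv:2612.23660 (2026), Theorem 1.6.

\bibitem{Lev} C. D. Levermore, Commun. Partial Differ. Equ. \textbf{13}, 495
(1988).

\bibitem{Kruzhkov} S. N. Kruzhkov, Math. USSR Sb. \textbf{10}, 217 (1970).

\bibitem{CS} W. Craig and B. Simon, Duke Math. J. \textbf{50}, 551 (1983).

\bibitem{Laurens} T. Laurens, \emph{KdV on an incoming tide}, Nonlinearity
\textbf{35}, 343 (2022); arXiv:2104.11748, Theorems 1.1 and 1.2.

\bibitem{Bourgain} J. Bourgain, Geom. Funct. Anal. \textbf{3}, 209 (1993).

\bibitem{KV} R. Killip and M. Vi\c{s}an, Ann. of Math. \textbf{190}, 249 (2019).

\bibitem{JM} R. Johnson and J. Moser, Commun. Math. Phys. \textbf{84}, 403
(1982).

\bibitem{Kotani} S. Kotani, in \emph{Stochastic Analysis}, edited by K. It\^o
(North-Holland, Amsterdam, 1984), p.~225.

\bibitem{refl} W. Craig, Commun. Math. Phys. \textbf{126}, 379 (1989);
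M. Sodin and P. Yuditskii, Comment. Math. Helv. \textbf{70}, 639 (1995).

\end{thebibliography}

\end{document}
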